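\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\sE}{\mathscr E}
\newcommand{\sK}{\mathscr K}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
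\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\nb}{\overline\nabla{}}
\newcommand{\pb}{\overline\partial{}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\bn}[2]{\Vert#1\Vert_{(#2)}}

\title[Free-boundary Euler at sharp regularity]{Sharp a priori estimates and well-posedness for the 3D compressible free-boundary Euler equations with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a priori estimates and Hadamard local well-posedness for a compressible liquid with surface tension in three dimensions, with velocity and density in $H^s$, for every $s>5/2$ that is not a half-integer. For all other $s>3/2$ the estimates are false. No additional regularity of the vorticity is assumed, the time of existence involves no additional boundary norm, and solutions continue as long as they remain Lipschitz and nondegenerate. The $H^s$ bound involves one boundary norm of the data, which we show to be necessary. The proof rests on space-time finite differences and on a flattening of the domain that is regularizing and causal.
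\end{abstract}

\maketitle

\section{Introduction}

In this paper we find the Sobolev spaces in which the free-boundary Euler equations for a compressible liquid with surface tension admit a priori estimates (Theorems \ref{T1} and \ref{T3}), and we prove that the equations are well-posed in them (Theorem \ref{T2}). The lowest regularity reached previously is, to our knowledge, $H^3$, in the a priori estimates of Disconzi and Kukavica \cite{DK}. These require additional smoothness of the vorticity and of the boundary values of the data.

Let $\TT=\RR/2\pi\mathbb Z$. As in \cite{DK}, the fluid is horizontally periodic and lies on a flat bottom. It occupies the domain
\[
\Om(t)=\{y=(y',y_3):\ y'\in\TT^2,\ 0<y_3<\psi(t,y')\},
\]
whose upper boundary $\Ga(t)$ need not be flat initially. The velocity $u=(u',u_3)$, the density $\varrho>0$, and the height $\psi>0$ satisfy
\begin{subequations}\label{E}
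\begin{alignat}{2}
\varrho(\pa_t+u\cdot\nabla)u+\nabla p&=0&\quad&\text{in }\Om(t),\label{Ea}\\
(\pa_t+u\cdot\nabla)\varrho+\varrho\dive u&=0&&\text{in }\Om(t),\label{Eb}\\
\pa_t\psi&=u\cdot N&&\text{on }\Ga(t),\label{Ec}\\
p&=\sigma\cH&&\text{on }\Ga(t),\label{Ed}\\
u_3&=0&&\text{on }\{y_3=0\}.\label{Ee}
\end{alignat}
\end{subequations}
Here $\sigma>0$, $\nb=(\pa_1,\pa_2)$, $N=(-\nb\psi,1)$, and
\[
\cH=-\nb\cdot\frac{\nb\psi}{\sqrt{1+|\nb\psi|^2}}=-a^{ij}\pa_{ij}\psi,
\]
where $a=a(\nb\psi)$ is the Hessian of $\xi\mapsto\sqrt{1+|\xi|^2}$ at $\nb\psi$. The pressure is a smooth function $p(\varrho)$ on $(0,\infty)$ with $p'>0$. Since $\cH$ has mean zero, there are no solutions unless $p(\bar\varrho)=0$ for some $\bar\varrho>0$, so we assume this. We call $(u,\varrho,\psi)=(0,\bar\varrho,1)$ the rest state.

\begin{notation}
We set $\Om=\TT^2\times(0,1)$, $\Ga_0=\TT^2\times\{0\}$, and $\Ga_1=\TT^2\times\{1\}$. We write $\pa_0=\pa_t$, $\pb=(\pa_0,\pa_1,\pa_2)$, and $\pa$ for the full space-time gradient. Repeated indices are summed, with $\alpha$ running from $0$ to $3$. Smooth means $C^\infty$ up to the boundary. All constants may depend on $s$, $\sigma$, and the equation of state, and dependence on a norm means dependence on an upper bound for it.
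\end{notation}

If $s>5/2$ is not a half-integer, we write
\begin{equation}\label{ktheta}
s=k-\tfrac12+\theta,\qquad k\in\{3,4,\dots\},\quad 0<\theta<1 .
\end{equation}
We measure a solution at time $t$ by the quantities
\begin{align*}
\sK&=\norm{(u,\varrho)}_{W^{1,\infty}(\Om(t))}+\norm{1/\varrho}_{L^\infty}+\norm{\psi}_{W^{1,\infty}}+\norm{1/\psi}_{L^\infty},\\
\sM_s&=\norm{(u,\varrho)}_{H^s(\Om(t))}+\norm{1/\varrho}_{L^\infty}+\norm{\psi}_{W^{1,\infty}}+\norm{1/\psi}_{L^\infty},\\
\sN_s&=\sM_s+\norm{\pa_t^k\psi}_{H^{2\theta}(\TT^2)}.
\end{align*}
The norm of $H^s(\Om(t))$ is defined by restriction from $\TT^2\times\RR$, so that $\sK\le C\sM_s$. Our main result is the following.

\begin{theorem}\label{T1}
Let $s$ be as in \eqref{ktheta}, and consider a smooth solution of \eqref{E} on $[0,T]$.

\emph{(i)} There is $C_*$, depending only on $T$, $\sN_s(0)$, and $\sup_{[0,T]}\sK$, such that
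\begin{equation}\label{main}
\sN_s(t)+\sum_{j<k}\norm{\pa_t^j\psi(t)}_{H^{s+3/2-j}}\le C_*,\qquad 0\le t\le T.
\end{equation}

\emph{(ii)} There is $T_*\in(0,1]$, depending only on $\sM_s(0)$, such that $\sK(t)\le\sK(0)+1$ for $t\le\min(T,T_*)$. On this interval, \eqref{main} thus holds with $C_*$ depending only on $\sN_s(0)$.
\end{theorem}

To state well-posedness, put $U^\flat(t,x)=(p,u)(t,x',x_3\psi(t,x'))$ for $x\in\Om$. We regard the state of the fluid as the element $d=(U^\flat,\psi,\pa_t\psi,\dots,\pa_t^k\psi)$ of
\[
\HH^s=H^s(\Om)^4\times\prod_{j=0}^{k-1}H^{s+3/2-j}(\TT^2)\times H^{2\theta}(\TT^2).
\]
For any $d\in\HH^s$ with positive height and density, \eqref{Ea}--\eqref{Eb} determine $\pa_t^jU^\flat\in H^{s-j}(\Om)$ for $j<k$. Let $\cD^s$ be the set of such $d$ for which \eqref{Ec}--\eqref{Ee} hold together with their first $k-1$ time derivatives. These are the usual compatibility conditions. By \eqref{Ec}, an element of $\cD^s$ is determined by $(u,\varrho,\psi)$.

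\begin{theorem}\label{T2}
Let $s$ be as in \eqref{ktheta}. For every $A$ there is $T_*>0$ such that each $d_0\in\cD^s$ with $\sM_s\le A$ is the initial state of a unique classical solution $d\in C([0,T_*];\cD^s)$ of \eqref{E}. The map $d_0\mapsto d$ is continuous from this subset of $\HH^s$ to $C([0,T_*];\HH^s)$. If the maximal time of existence in $\cD^s$ is finite, then $\sK$ is unbounded as that time is approached.
\end{theorem}

If all entries of $d_0$ but the last have the required regularity, then \eqref{Ec} already gives $\pa_t^k\psi\in H^\theta$, so $d_0\in\cD^{s-\theta/2}$. Thus compatible $H^s$ data always generate a unique classical solution. The condition $\pa_t^k\psi\in H^{2\theta}$ is needed only to keep this solution in $H^s$. Our last theorem shows that neither this condition nor the range of $s$ can be improved.

\begin{theorem}\label{T3}
\emph{(i)} Let $s$ be as in \eqref{ktheta} and $T>0$. For every smooth solution on $[0,T]$, the norm $\norm{\pa_t^k\psi(0)}_{H^{2\theta}}$ is bounded by a constant depending only on $T$, $1/T$, and $\sup_{[0,T]}\sM_s$.

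\emph{(ii)} Let $s$ be as in \eqref{ktheta}. There is a sequence of smooth solutions on a common interval $[0,T_*]$ along which $\psi(0)=1$,
\[
\norm{(u,\varrho-\bar\varrho)(0)}_{H^s}\to0,\qquad \norm{\pa_t^k\psi(0)}_{H^r}\to0\quad\text{for all }r<2\theta,
\]
and $\sup_{[0,T]}\norm{(u,\varrho)}_{H^s}\to\infty$ for every $T\in(0,T_*]$.

\emph{(iii)} Let $3/2<s<5/2$ or $s\in\{5/2,7/2,\dots\}$, and let $\ep>0$. There is a smooth solution on an interval $[0,T]$, $T\le\ep$, which equals the rest state near $\pa\Om$ and satisfies $\norm{(u,\varrho-\bar\varrho)(0)}_{H^s}\le\ep$ and $\norm{u(T)}_{H^s}\ge1/\ep$.
\end{theorem}

For comparison with \cite{DK}, we spell out the case $s=3$.

\begin{corollary}\label{C1}
For a smooth solution, $\sM_3$ is bounded in terms of $\sM_3(0)$ and $\norm{\Delta\dive u(0)}_{H^{-1}(\Ga(0))}$ during a time depending only on $\sM_3(0)$. Conversely, a bound for $\sM_3$ on a given interval $[0,T]$ implies a bound for $\norm{\Delta\dive u(0)}_{H^{-1}(\Ga(0))}$.
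\end{corollary}

The flow of an $H^3$ velocity is bounded in $H^3$, so the corollary also gives the Lagrangian bounds of \cite{DK}. There the initial surface is flat, the equation of state is restricted by $(p/\varrho)'>0$, and both the time and the bound depend on four further norms of the data:
\[
\norm{\curl u}_{H^{2.5+\delta}},\qquad\norm{u}_{H^3(\Ga_1)},\qquad\norm{\varrho}_{H^3(\Ga_1)},\qquad\norm{\Delta\dive u}_{H^{-1}(\Ga_1)}.
\]
We see that the first three are not needed. The fourth, regarded in \cite{DK} as technical, is not needed for the time but is necessary for the bound.

We briefly recall the other related work. For $\sigma>0$, well-posedness with $H^4$ velocity was proved by Coutand, Hole, and Shkoller \cite{CHS}, and the incompressible limit was studied by Disconzi and C.~Luo \cite{DL}. C.~Luo and J.~Zhang \cite{LZ} treated graphs over $\RR^2$ in $H^s$ for integers $s\ge4$, with estimates uniform in the Mach number and, under the Taylor sign condition, in $\sigma$. Their energy contains $\nb\pa_t^s\psi$ in $L^2$, which is our boundary norm when $s$ is an integer. Trakhinin and Wang \cite{TW} used Nash--Moser iteration for the magnetohydrodynamic problem, and Huang, Li, and Wang \cite{HLW} allowed contact angles in two dimensions.

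For $\sigma=0$, existence is due to Lindblad \cite{Lin}; see also the a priori estimates in \cite{Li}. T.~Luo and R.~Zhang \cite{LRZ} recently proved Hadamard well-posedness for $s>3$, with half a derivative more on the enthalpy and the divergence. The threshold $5/2$ was reached for incompressible fluids without surface tension in \cite{WZZZ,IPTT}. Without a boundary, one can go below $5/2$ if the vorticity is smoother \cite{QW}.

We do not treat surfaces that are not graphs, and our constants are not uniform as $\sigma\to0$. At half-integers we do not look for a smaller space of data with nonlocal compatibility conditions, of the kind used in \cite{Au,LRZ}.

\subsection{Strategy and organization of the paper}
We apply a high-order backward difference, with step $\tau$, in time or in a horizontal direction. The difference of $(p,u)$ has size $\tau^s$ in the interior, but only $\tau^{s-1/2}$ on the boundary. On the other hand, the differences satisfy the linearized boundary conditions up to errors of size $\tau^{s+1/2}$. The two half powers cancel, and this uses only Lipschitz bounds.

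Two constructions make the argument possible. First, we flatten the domain by averaging $\psi$ over space and over past times. This is a space-time version of the regularizing diffeomorphism of Lannes \cite{La}, and it makes the coefficients as regular as the solution. Second, we extend the solution to negative times. The extension of $\pa_t^k\psi(0)$ has parabolic scaling, which explains the exponent $2\theta$. The boundary conditions fail for $t<0$, but the errors act only during a time of order $\tau$.

We also use several familiar devices: Tao's frequency envelopes \cite{Tao} (see \cite{IPTT,LRZ} for free boundaries), the recovery of normal derivatives from the vorticity \cite{Sch}, the correction of data to higher compatibility \cite{RM}, and the Nash--Moser theorem in Lagrangian coordinates, as in \cite{Lin}.

Section \ref{S2} contains auxiliary results. Section \ref{S3} contains the energy estimates, and Section \ref{S4} the estimates for the curl and the normal derivative. Theorem \ref{T1} and Corollary \ref{C1} are proved in Section \ref{S5}, Theorem \ref{T2} in Section \ref{S6}, and Theorem \ref{T3} in Section \ref{S7}.

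\section{Auxiliary results}\label{S2}

Unless stated otherwise, $s$ is as in \eqref{ktheta}. We fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$.

\subsection{The equations in a fixed domain}
Let $\Phi(t,x)$ satisfy $\Phi=0$ on $\Ga_0$, $\Phi=\psi$ on $\Ga_1$, and $J=\pa_3\Phi>0$. Put $U(t,x)=(p,u)(t,x',\Phi(t,x))$; we keep the names $p,u$ for its components. The choice $\Phi=x_3\psi$ gives $U^\flat$. Set $\gamma=1/(\varrho p'(\varrho))$ and
\[
N=(-\nb\Phi,1),\quad w=u\cdot N-\pa_t\Phi,\quad A^0=\operatorname{diag}(\gamma,\varrho,\varrho,\varrho),\quad L(\xi)=\begin{pmatrix}0&\xi^T\\ \xi&0\end{pmatrix}.
\]
Then \eqref{Ea}--\eqref{Eb} become the symmetric hyperbolic system
\begin{equation}\label{sys}
\cA^\alpha\pa_\alpha U=0,
\end{equation}
where
\[
\cA^0=JA^0,\qquad \cA^i=J(u_iA^0+L(e_i))\quad(i=1,2),\qquad \cA^3=wA^0+L(N).
\]
Conditions \eqref{Ec} and \eqref{Ee} say that $w=0$ on $\pa\Om$.

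We use three standard facts. First, if $r$ exceeds half the dimension, then
\begin{equation}\label{prod}
H^{r-i}\cdot H^{r-j}\subset H^{r-i-j},\qquad i,j\ge0,\quad i+j\le r.
\end{equation}
Second, let $\Theta$ be a bi-Lipschitz map of $\Om$ onto $\Om$ or $\Om(t)$, with $\nabla\Theta\in H^{r-1}$ and $r>5/2$. Then composition with $\Theta^{\pm1}$ is bounded on $H^{r'}$ for $0\le r'\le r$. This is clear for $r'\le1$, and follows in general from the chain rule and \eqref{prod}. Third, if $a\in H^r(\TT^2)$ is uniformly elliptic and $r>1$, then $\norm f_{H^{r'+2}}\les\norm{a^{ij}\pa_{ij}f}_{H^{r'}}+\norm f_{L^2}$ for $0\le r'\le r$.

\begin{lemma}\label{Lell}
Consider a smooth solution on $[0,T]$.

\emph{(i)} The space-time norms $\norm\psi_{W^{2,\infty}}$ and $\norm{\nb^2\psi}_{C^{1/2}}$ on $[0,T]\times\TT^2$ are bounded in terms of $\sup\sK$.

\emph{(ii)} At each time, with $\psi_j=\pa_t^j\psi$,
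\[
\sum_{j<k}\big(\norm{\pa_t^jU^\flat}_{H^{s-j}}+\norm{\psi_j}_{H^{s+3/2-j}}\big)+\norm{\psi_k}_{H^\theta}\le C(\sM_s).
\]
\end{lemma}

\begin{proof}
(i) The equations bound $\pa_t(p,u)$ and $\pa_t\psi$, so the traces of $p$ and $u$ are Lipschitz in $(t,y')$. Let $P$ be the trace of $p$. By \eqref{Ed},
\[
-\sigma\nb\cdot(a\nb\,\pb\psi)=\pb P\in L^\infty .
\]
The De Giorgi--Nash theorem gives a H\"older bound for $\nb\psi$, hence for $a$. Schauder estimates then bound $\nb\,\pb\psi$. Thus $a$ is Lipschitz, and $\pb\psi$ is bounded in $W^{2,4}(\TT^2)$; see \cite[Chapters 8, 9]{GT}. Differentiating \eqref{Ec} bounds $\pa_t^2\psi$. Finally, $\nb^2\psi$ is bounded in $W^{1,4}(\TT^2)\subset C^{1/2}$ and is Lipschitz in time with values in $L^4$. The inequality $\norm f_{L^\infty}^2\les\norm f_{L^4}\norm f_{W^{1,4}}$ gives its H\"older continuity in time.

(ii) By the above, $\psi\in H^3$. If $\psi\in H^r$ with $r\ge3$, then $U^\flat\in H^{\min(r,s)}$, and \eqref{Ed} gives $\psi\in H^{\min(r+1,s+3/2)}$. Iteration proves the bounds for $j=0$. Suppose that they hold for all indices below $j\le k$. By \eqref{prod}, $\psi_j=\pa_t^{j-1}(u\cdot N)\in H^{s+1/2-j}$, which is the claim if $j=k$. If $j<k$, then \eqref{sys} and \eqref{prod} give $\pa_t^jU^\flat\in H^{s-j}$. Applying $\pa_t^j$ to \eqref{Ed}, we get $a^{il}\pa_{il}\psi_j\in H^{s-1/2-j}$, and so $\psi_j\in H^{s+3/2-j}$.
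\end{proof}

\subsection{Space-time norms}
Fix $\nu=\frac12\min(\theta,1-\theta)$, an integer $n>s+2$, and $m=n^2$. Note that $s-\nu\ge5/2+\nu$. The letters $\la,\mu$ range over $\{1,2,4,\dots\}$. An \emph{envelope} is a positive sequence with $c_1=1$ and $2^{-\nu}\le c_{2\la}/c_\la\le2^\nu$. We put $c(\tau)=c_\la$ when $\la\le1/\tau<2\la$. All constants below are independent of the envelope.

Let $I$ be a closed interval, let $\mathcal O$ be $\Om$, $\TT^3$, or $\TT^2$, and put $X=L^\infty(I;L^2(\mathcal O))$. We regard $\Om$ as a subset of $\TT^3$. If $I=\RR$ and $\mathcal O$ is a torus, let $\Delta_\la$ be the inhomogeneous Littlewood--Paley projections in space-time, and set
\[
\bn fr=\sup_\la\la^rc_\la^{-1}\norm{\Delta_\la f}_X,\qquad \tfrac12\le r\le s+\tfrac32 .
\]
In the other cases $\bn fr$ is the infimum over all extensions. The same notation applies to functions of $x$ alone, such as $f(t)$, viewed as independent of time.

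Let $e$ be a coordinate direction in $I\times\mathcal O$, with $e_0$ the direction of time and with $e_3$ excluded if $\mathcal O=\Om$. We set
\[
\delta f=f-f(\cdot-\tau e),\qquad [f]_{r,e}=\norm f_X+\sup_{0<\tau\le\tau_0}\frac{\norm{\delta^mf}_X}{\tau^rc(\tau)},
\]
where differences are measured on the set where they are defined. The value of $\tau_0\in(0,1]$ affects only constants.

\begin{lemma}\label{Lcalc}
The following hold for smooth functions with bounded derivatives, uniformly in $I$ if its length is bounded below, and whenever the indices are in the above range.
\begin{enumerate}
\item[(i)] If $\norm{\pa^jf_\la}_X\le\la^{j-r}c_\la$ for $0\le j\le n$, then $\bn{\sum f_\la}r\les1$.
\item[(ii)] $\bn{fg}r\les\norm f_{L^\infty}\bn gr+\bn fr\norm g_{L^\infty}$. Also $\bn{G(f)}r\les1+\bn fr$ if $f$ ranges in a fixed compact set near which $G$ is smooth.
\item[(iii)] $\bn{f|_{\Ga_i}}{r-1/2}\les\bn fr$, and $\norm f_{C^b}\les\bn fr$ for non-integer $0<b\le r-\nu-\frac12\dim\mathcal O$.
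\item[(iv)] $\bn f{r'}\le\ep\bn fr+C_\ep\norm f_X$ for $r'<r$, and $\bn fr\sim\norm f_X+\bn{\pa f}{r-1}$.
\item[(v)] $\norm{\delta^jf}_X\les\tau^rc(\tau)\bn fr$ for $n\le j\le m$, and
\begin{gather}
\bn{\pa_ef}{r-1}\le\ep\bn fr+C_\ep[f]_{r,e},\label{aniso}\\
\bn fr\sim[f]_{r,e_0}+\sup_{t\in I}\bn{f(t)}r.\label{slices}
\end{gather}
If $\mathcal O$ is a torus, then $\bn fr\sim\sum_e[f]_{r,e}$.
\item[(vi)] If $\pa_t^jf(0)=0$ for $j<k$, then $\norm{f(t)}_{L^2}\les|t|^{s-1/2}c(|t|)\bn f{s-1/2}$ for $0<|t|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let first $I=\RR$ and let $\mathcal O$ be a torus. Bernstein's inequalities hold in $X$, since it is translation invariant. Part (i) follows by summing $\norm{\Delta_\mu f_\la}_X\les\min(1,\la/\mu)^n\la^{-r}c_\la$. Part (ii) follows from (i) by the decompositions of Bony and Meyer \cite[Section 2.8]{BCD}, which use only $\norm{fg}_X\le\norm f_{L^\infty}\norm g_X$. Parts (iii) and (iv) follow from (i) and Bernstein's inequalities.

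The first claim of (v) follows from $\norm{\delta^j\Delta_\la f}_X\les\min(1,\la\tau)^j\norm{\Delta_\la f}_X$. Next, take $\kappa_0\in C_c^\infty(\frac12,1)$ with integral one, and define $S_\tau$ by letting $f-S_\tau f$ be the average, against $\kappa_0(b)\,db$, of the $m$-th differences of $f$ with step $b\tau e$. Then $\norm{\pa_eS_\tau f}_X\les\tau^{-1}\norm f_X$. The choice $\tau=1/(\ep\la)$ gives
\[
\norm{\pa_e\Delta_\la f}_X\le C\ep\la\norm{\Delta_\la f}_X+C_\ep\la^{1-r}c_\la[f]_{r,e},
\]
an inequality which is trivial if $\tau>\tau_0$. This proves \eqref{aniso}. Summing over $e$ and using (iv) gives $\bn fr\sim\sum_e[f]_{r,e}$, and \eqref{slices} follows.

For (vi), subtract from each $\Delta_\la f$ its Taylor polynomial in $t$ of degree $k-1$. The remainder is at most $C\min(|\la t|^k,|\la t|^{k-1})\norm{\Delta_\la f}_X$. The sum over $\la$ has the stated size because $k-1+\nu<s-\frac12<k-\nu$.

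In general we use Seeley's extension operator \cite{See} in $t$ and in $x_3$. It is bounded on $L^\infty$, on $X$, and on the Sobolev spaces of integer order based on them. By (i), it is bounded for $\bn\cdot r$. A derivative of the extension of $f$ is a sum of similar operators applied to $\pa f$ and $f$, which gives (iv). The extension is also bounded for $[\cdot]_{r,e}$. Indeed, extension in one variable commutes with differences in the others, and in its own variable the $m$-th modulus of smoothness is equivalent to the $K$-functional \cite[Chapter 6]{DVL}.
\end{proof}

The reason for taking $m$ large is that in each term of the Leibniz formula some factor receives at least $n$ differences.

\begin{lemma}\label{Ldiff}
For $r\ge3/2$ and smooth $G$ we have
\begin{align}
\norm{\delta^m(fg)-f\delta^mg}_X&\les\tau^rc(\tau)\big(\norm{\pa f}_{L^\infty}\bn g{r-1}+\bn fr\norm g_{L^\infty}\big),\label{D1}\\
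\norm{\delta^m(fg)-f\delta^mg-g\delta^mf}_X&\les\tau^{s+1/2}c(\tau)\big(\norm{\pa f}_{L^\infty}\bn g{s-1/2}+\bn fs\norm g_{C^{1/2}}\big),\label{D2}\\
\norm{\delta^mG(f)-G'(f)\delta^mf}_X&\le C(\norm f_{W^{1,\infty}})\,\tau^{s+1}c(\tau)(1+\bn fs).\label{D3}
\end{align}
\end{lemma}

\begin{proof}
We have $\delta^m(fg)=\sum_j\binom mj(\delta^jf)\,(\delta^{m-j}g)(\cdot-j\tau e)$. If $1\le j<n$, we bound the first factor by $C\tau\norm{\pa f}_{L^\infty}$ and apply Lemma \ref{Lcalc}(v) to the second. If $j\ge n$, we apply that lemma to the first factor. This gives \eqref{D1}. For \eqref{D2} we use in addition that $\delta^{m-j}g$, for $j<m$, and $g(\cdot-m\tau e)-g$ are bounded by $C\tau^{1/2}\norm g_{C^{1/2}}$.

For \eqref{D3}, fix a point $z$. At the points $z-j\tau e$, $0\le j\le m$, expand $G(f)$ to order $n$ in powers of $f-f(z)=O(\tau)$. The remainder is $O(\tau^{n+1})$, hence $O(\tau^{s+1}c(\tau))$. The constant and linear terms contribute $G'(f)\delta^mf$ at $z$. When $\delta^m$ is applied to a monomial of degree $2\le l\le n$, some factor receives at least $m/l\ge n$ differences, and the others are $O(\tau)$. The result is at most $C\tau\sum_{j\le m-n}|\delta^nf(z-j\tau e)|$, and Lemma \ref{Lcalc}(v) applies.
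\end{proof}

\begin{lemma}\label{LC}
Let $W$ be a smooth solution of $\pa_tW+B^j\pa_jW=f$ on $I\times\TT^3$, where $I\ni0$ is bounded. Suppose that $S>0$ and all $SB^j$ are symmetric, and that $S$, $S^{-1}$, and $B$ are bounded in $W^{1,\infty}$. Then, for $i=0$ and for $i=1$,
\[
\bn{W(t)}r\les\bn{W(0)}r+\Big|\int_0^t\big(\bn{f(t')}r+\norm{\nabla^iW(t')}_{L^\infty}\bn{B(t')}{r+1-i}\big)\,dt'\Big| .
\]
\end{lemma}

\begin{proof}
Here $\Delta_\la$ acts in $x$. Split $B=B_<+B_>$ at frequency $\la/8$. The usual commutator estimate gives
\[
\norm{[\Delta_\la,B_<]\nabla W}_{L^2}\les\norm{\nabla B}_{L^\infty}\sum_{\mu\sim\la}\norm{\Delta_\mu W}_{L^2}.
\]
The $L^2$ norm of $[\Delta_\la,B_>]\nabla W$ is at most $C\norm{B_>}_{L^2}\norm{\nabla W}_{L^\infty}$. Writing $B_>\nabla W=\nabla(B_>W)-(\nabla B_>)W$, we see that it is also at most $C(\la\norm{B_>}_{L^2}+\norm{\nabla B_>}_{L^2})\norm W_{L^\infty}$. Now apply the $L^2$ energy estimate to $\Delta_\la W$, multiply by $\la^r/c_\la$, take the supremum, and use Gronwall's inequality.
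\end{proof}

\section{Energy estimates}\label{S3}

For an envelope $c$, set
\[
\sE(t)=\bn{U^\flat(t)}s+\sum_{j<k}\bn{\pa_t^j\psi(t)}{s+3/2-j}+\sup_\mu\mu^{2\theta}c_{\mu^2}^{-1}\norm{\Delta_\mu(\pa_t^k\psi(t))}_{L^2}.
\]
Theorem \ref{T1} will follow from the next statement.

\begin{proposition}\label{P}
Consider a smooth solution on $[0,T]$ for which $T$, $\sup\sK$, and $\sE(0)$ are at most $K$. Then $\sE(t)\le C(K)$ and $\sK(t)\le\sK(0)+C(K)t^\nu$ on $[0,T]$.
\end{proposition}

\begin{assumption}
Until the end of Section \ref{S51} we assume the hypotheses of Proposition \ref{P}, and constants may depend on $K$. We write $Q_t=(-\infty,t]\times\Om$ and $\Sigma_t=(-\infty,t]\times\TT^2$.
\end{assumption}

\subsection{Extension to negative times}

\subsubsection{The surface}
With $\psi_j=\pa_t^j\psi(0)$, define the smooth function
\[
\psi^*=\sum_\mu\chi(\mu t)\sum_{j<k}\frac{t^j}{j!}\Delta_\mu\psi_j+\sum_\mu\chi(\mu^2t)\frac{t^k}{k!}\Delta_\mu\psi_k .
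\]
By Lemma \ref{Lcalc}(i), the first sum is bounded in $\bn\cdot{s+3/2}$. In the second sum, put $\la=\mu^2$. Since $k+\theta=s+\frac12$, the corresponding term is $O(\la^{-s-1/2}c_\la)$ in $X$. Each derivative costs at most a factor $\la$, and so does $\nb^2$. Hence $\bn{\psi^*}{s+1/2}+\bn{\nb^2\psi^*}{s-1/2}\les1$.

Let $\tilde\psi$ be any smooth extension of $\psi$ to $t<0$. Then $\tilde\psi-\psi^*$ vanishes to order $k+1$ at $t=0$. By Lemma \ref{Lcalc}(i), the two norms above of $\chi(t/\ep)(\tilde\psi-\psi^*)$ are $O(\ep^{1-\theta-\nu})$ as $\ep\to0$. We add this function to $\psi^*$, with $\ep$ so small that these norms are at most one. Then $\psi^*$ matches $\psi$ to infinite order at $t=0$.

For $t\le0$ we now define $\psi=\psi_0+\chi(t/T_0)(\psi^*-\psi_0)$, with $T_0=T_0(K)$ so small that $\psi\ge1/(2K)$. The extended function is smooth on $\Sigma_T$. By Lemmas \ref{Lcalc}(iii) and \ref{Lell}(i),
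\begin{align}
\bn\psi{s+1/2}+\bn{\nb^2\psi}{s-1/2}&\les1\quad\text{on }\Sigma_0,\label{psipast}\\
\norm\psi_{W^{2,\infty}}+\norm{\nb^2\psi}_{C^{1/2}}&\les1\quad\text{on }\Sigma_T.\label{psilow}
\end{align}

\subsubsection{The flattening}
Write $z=(t,x')$. Choose $0\le\kappa\in C_c^\infty((0,1)\times\RR^2)$ with integral one, and set
\[
\Phi(z,x_3)=x_3\int\kappa(z')\,\psi\big(z-\ep_0(1-x_3)z'\big)\,dz'.
\]
Then $\Phi=0$ on $\Ga_0$ and $\Phi=\psi$ on $\Ga_1$. By \eqref{psilow}, $\norm\Phi_{W^{2,\infty}(Q_T)}\les1$, and $J\ge1/(4K)$ if $\ep_0=\ep_0(K)$ is small. We claim that
\begin{equation}\label{Phi}
\norm\Phi_{(s+1),Q_t}\les\norm\psi_{(s+1/2),\Sigma_t},\qquad 0\le t\le T.
\end{equation}
The restriction of $\Phi$ to $Q_t$ depends only on that of $\psi$ to $\Sigma_t$, so we may replace $\psi$ by any extension from $\Sigma_t$. Let $\Phi_\la$ be the contribution of $\Delta_\la\psi$, with $\la\ge2$. Each derivative of $\Phi_\la$ is a sum of averages of derivatives of $\Delta_\la\psi$, at the scale $b=\ep_0(1-x_3)$, against smooth compactly supported kernels. On functions of frequency $\la$, such an average has norm $O(\min(1,(\la b)^{-1}))$ in $L^\infty_tL^2_{x'}$. The $L^2$ norm of this factor in $x_3$ is $O(\la^{-1/2})$. Thus $\norm{\pa^j\Phi_\la}_X\les\la^{j-1/2}\norm{\Delta_\la\psi}_X$. This is also true for $\la=1$, and Lemma \ref{Lcalc}(i) gives \eqref{Phi}.

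From now on $U$ is defined with this $\Phi$. We have $U(t)=U^\flat(t)\circ\Theta$, where $\Theta=(x',\Phi/\psi)$. If $\Phi(t)$ and $\psi(t)$ are bounded in $H^{s+1/2}$, then composition with $\Theta^{\pm1}$ is bounded on $L^2$ and on $H^{s+1/2}$, and by interpolation
\begin{equation}\label{comp}
\bn{U(t)}s\sim\bn{U^\flat(t)}s .
\end{equation}
By \eqref{psipast} and \eqref{Phi}, this applies at $t=0$. Hence $\bn{U(0)}s\les1$.

\subsubsection{The velocity and the pressure}
After division by $J$, the system \eqref{sys} depends on $\Phi$ only through $J^{-1}$ and $J^{-1}\pb\Phi$, and it is symmetric hyperbolic for all values of these coefficients. Extend them, as well as $u(0)$ and $\log\varrho(0)$, to $\TT^3$. They are smooth and bounded in $H^{5/2+\nu/2}$. The classical theory \cite{Kato} gives a smooth solution on $[-2T_1,0]\times\TT^3$, with $T_1=T_1(K)\le1$ and with bounded Lipschitz norm. Lemma \ref{LC} with $i=1$ and Gronwall's inequality give $\bn{U(t)}s\les1$ on this interval. Using the equation to express $\pa_tU$, and then \eqref{aniso} in the spatial directions, we obtain
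\[
\bn Us\les1+\bn U{s-1}+\bn{\nabla U}{s-1}\le\ep\bn Us+C_\ep
\]
on $[-2T_1,0]\times\TT^3$. Hence $\bn Us\les1$ there.

We restrict this solution to $\Om$ and replace it, for $t\le0$, by $U(0)+\chi(t/T_1)(U-U(0))$. The time derivatives at $t=0$ from the two sides agree, since both are computed from \eqref{sys}. Thus $U$ is smooth on $Q_T$, solves \eqref{sys} for $t\ge-T_1$, and satisfies $\norm U_{W^{1,\infty}(Q_T)}\les1$. The function
\[
M(t)=1+\norm U_{(s),Q_t}
\]
is finite and nondecreasing, and $M(0)\les1$. Our goal is to bound $M(T)$. We take $\tau_0=T_1/m$.

\subsubsection{The errors in the boundary conditions}
Define
\[
g_0=u_3|_{\Ga_0},\qquad g_1=u\cdot N|_{\Ga_1}-\pa_t\psi,\qquad g_2=p|_{\Ga_1}-\sigma\cH .
\]
These functions are smooth and vanish for $t\ge0$. On $\Sigma_0$ we have $\bn{g_i}{s-1/2}\les1$, by \eqref{psipast} and $M(0)\les1$. Lemma \ref{Lcalc}(v) for $t\le0$ and Lemma \ref{Lcalc}(vi) for $t>0$ give
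\begin{equation}\label{g}
\norm{\delta^mg_i(t)}_{L^2}\les\tau^{s-1/2}c(\tau)\mathbf 1_{\{t\le m\tau\}},\qquad t\le T.
\end{equation}
In particular, $\bn{g_i}{s-1/2}\les1$ on all of $\Sigma_T$.

\subsection{Regularity of the moving boundary}

\begin{lemma}\label{Lsurf}
For $0\le t\le T$, with norms taken on $\Sigma_t$ and $Q_t$,
\[
\bn\psi{s+1/2}+\bn{\nb\psi}s+\bn{\nb^2\psi}{s-1/2}+\bn\Phi{s+1}\les M(t).
\]
\end{lemma}

\begin{proof}
From $\pa_t\psi=u\cdot N-g_1$ and Lemma \ref{Lcalc} we get $\bn\psi{s+1/2}\les M+\bn{\nb\psi}{s-1/2}$. Next, apply $\delta^m$ to $\sigma a^{ij}\pa_{ij}\psi=g_2-p$. By \eqref{D1} and \eqref{psilow},
\[
\norm{a^{ij}\pa_{ij}\delta^m\psi}_X\les\tau^{s-1/2}c(\tau)\big(M+\bn{\nb\psi}{s-1/2}\big).
\]
Since $a$ is Lipschitz, $\norm{\nb^2f}_{L^2}\les\norm{a^{ij}\pa_{ij}f}_{L^2}+\norm{\nb f}_{L^2}$. Hence $\bn{\nb^2\psi}{s-1/2}\les M+\bn{\nb\psi}{s-1/2}$ by Lemma \ref{Lcalc}(v). Applying $\norm{\nb f}_{L^2}^2\les\norm f_{L^2}\norm{\nb^2f}_{L^2}$ to the dyadic blocks of the extension of $\psi$, we find
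\[
\bn{\nb\psi}s\les\bn\psi{s+1/2}+\bn{\nb^2\psi}{s-1/2}\les M+\bn{\nb\psi}{s-1/2}.
\]
The last term is absorbed by Lemma \ref{Lcalc}(iv). The bound for $\Phi$ follows from \eqref{Phi}.
\end{proof}

\subsection{Tangential differences}
In this subsection we prove that, with norms on $Q_t$,
\begin{equation}\label{tan}
E(t)^2\les M(t)+\int_0^tM^2,\qquad\text{where }E(t)=1+\sum_{\alpha=0}^2[U]_{s,e_\alpha}.
\end{equation}
Fix $e\in\{e_0,e_1,e_2\}$ and $\tau\le\tau_0$, and write
\[
V=(q,v)=\delta^mU,\qquad\Psi=\delta^m\psi,\qquad h=\tau^sc(\tau),\qquad D=\pa_t+u'|_{\Ga_1}\cdot\nb .
\]
At time $t$ these differences involve only values on $Q_t$. Lemmas \ref{Lcalc} and \ref{Lsurf} therefore give, with $M=M(t)$,
\begin{equation}\label{sizes}
\norm V_{L^2}+\norm{\nb\Psi}_{L^2}\les hM,\qquad\norm q_{L^2(\pa\Om)}+\norm{D\Psi}_{L^2}\les\tau^{-1/2}hM .
\end{equation}

\subsubsection{Energy identity}
The matrices $\cA^\alpha$ are smooth functions of $(U,\pa\Phi)$. Thus they are Lipschitz, and $\bn{\cA^\alpha}s\les M$ by Lemma \ref{Lsurf}. For $t\ge0$, \eqref{sys} and \eqref{D1} yield $\norm{\cA^\alpha\pa_\alpha V}_{L^2}\les hM$. Since $w=0$ on $\pa\Om$ for $t\ge0$, we have $\cA^3V\cdot V=2q\,v\cdot N$ there. Consequently,
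\begin{equation}\label{id}
\frac12\frac d{dt}\int_\Om\cA^0V\cdot V+\int_{\Ga_1}q\,v\cdot N-\int_{\Ga_0}qv_3=O(h^2M^2).
\end{equation}

\subsubsection{Estimate of the boundary integrals}
We claim that
\begin{equation}\label{lin}
v_3=r_0\ \text{ on }\Ga_0,\qquad v\cdot N=D\Psi+r_1,\quad q=-\sigma\nb\cdot(a\nb\Psi)+r_2\ \text{ on }\Ga_1,
\end{equation}
where
\begin{equation}\label{rem}
\norm{r_i(t)}_{L^2}\les\tau^{1/2}hM+\tau^{-1/2}h\mathbf 1_{\{t\le m\tau\}}.
\end{equation}
The terms $\delta^mg_i$ satisfy this bound by \eqref{g}, and $r_0=\delta^mg_0$. By \eqref{D2} with $f=\nb\psi$ and $g=u'|_{\Ga_1}$,
\[
\delta^m(u\cdot N)=v\cdot N-u'\cdot\nb\Psi+O_{L^2}(\tau^{1/2}hM),
\]
which gives the claim for $r_1$. Next we use \eqref{D2} with $f=a$ and $g=\nb^2\psi$, which is permitted by \eqref{psilow}, and then \eqref{D3} for $a(\nb\psi)$. We obtain
\[
-\delta^m\cH=a^{ij}\pa_{ij}\Psi+\frac{\pa a^{ij}}{\pa\xi_l}\pa_{ij}\psi\,\pa_l\Psi+O_{L^2}(\tau^{1/2}hM).
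\]
Since $a$ is a Hessian, $\pa a^{ij}/\pa\xi_l$ is symmetric in $i,j,l$. The coefficient of $\pa_l\Psi$ is therefore $\pa_i(a^{il})$, and the claim for $r_2$ follows.

By \eqref{lin}, on $\Ga_1$ we have
\[
q\,v\cdot N=-\sigma\nb\cdot(a\nb\Psi)\,D\Psi+r_2D\Psi+qr_1 .
\]
As $a$ and $u'$ are Lipschitz in space-time, integration by parts gives
\[
-\int_{\TT^2}\nb\cdot(a\nb\Psi)\,D\Psi=\frac12\frac d{dt}\int_{\TT^2}a\nb\Psi\cdot\nb\Psi+O(\norm{\nb\Psi}_{L^2}^2).
\]

\subsubsection{Finalizing the tangential estimate}
We bound the integrals of $qr_0$, $qr_1$, and $r_2D\Psi$ by \eqref{sizes} and \eqref{rem}. Then \eqref{id} becomes
\[
\frac d{dt}\Big(\int_\Om\cA^0V\cdot V+\sigma\int_{\TT^2}a\nb\Psi\cdot\nb\Psi\Big)\les h^2\big(M^2+\tau^{-1}\mathbf 1_{\{t\le m\tau\}}M\big).
\]
For $t\le0$ the energy in parentheses is $O(h^2)$, because $M(0)\les1$. Integrating, dividing by $h^2$, and taking the supremum over $\tau$, we obtain \eqref{tan}.

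\section{Estimates for the curl and the normal derivative}\label{S4}

\subsection{The curl}
Let $\omega(t,x)=(\curl u)(t,x',\Phi)$, where the curl is Eulerian. For $t\ge0$ the vorticity equation reads
\[
\pa_t\omega+b\cdot\nabla\omega=f,\qquad b=(u',w/J),
\]
where $f$ is the expression $\omega\cdot\nabla_yu-\omega\dive_yu$, a smooth function of $(\nabla U,\nabla\Phi)$. Thus $b$ is Lipschitz, $f$ is bounded, and $\bn{b(t)}s+\bn{f(t)}{s-1}\les M(t)$. Extend $b$, $f$, and $\omega(0)$ to $\TT^3$ and solve the transport equation there. The solution is bounded, and it equals $\omega$ in $\Om$ because $b$ is tangent to $\pa\Om$. Lemma \ref{LC} with $i=0$ gives
\begin{equation}\label{curl}
\bn{\omega(t)}{s-1}\les1+\int_0^tM .
\end{equation}

\subsection{The normal derivative}
For $t\ge0$ we have $|w|\les\operatorname{dist}(x,\pa\Om)$. We can therefore choose $\zeta(x_3)\in C_c^\infty(0,1)$, depending only on $K$, such that $\gamma\varrho w^2\le1/2$ on the support of $1-\zeta$.

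The function $\zeta U$ solves $\cA^\alpha\pa_\alpha(\zeta U)=\zeta'\cA^3U$. Take $\tilde\zeta\in C_c^\infty(0,1)$ with values in $[0,1]$ and equal to one on the support of $\zeta$. Replacing $\cA^0$ by $\tilde\zeta\cA^0+(1-\tilde\zeta)I$, and $\cA^j$ by $\tilde\zeta\cA^j$ for $j\ge1$, we obtain a system on $\TT^3$. Lemma \ref{LC} with $i=1$ gives
\begin{equation}\label{int}
\bn{\zeta U(t)}s\les1+\int_0^tM .
\end{equation}

By \eqref{sys} and the definition of $\omega$, the quantities
\[
\gamma w\,\pa_3p+N\cdot\pa_3u,\qquad|N|^2\pa_3p+\varrho w\,N\cdot\pa_3u,\qquad N\times\pa_3u
\]
are linear in $(\pb U,\omega)$, with coefficients that are smooth functions of $(U,\pa\Phi)$. On the support of $1-\zeta$ we have $|N|^2-\gamma\varrho w^2\ge1/2$, so they determine $\pa_3U$. Hence $(1-\zeta)\pa_3U$ is linear in $(\pb U,\omega)$, with coefficients that are smooth functions of $(x_3,U,\pa\Phi)$. From Lemma \ref{Lcalc}, \eqref{curl}, and \eqref{int} we conclude that
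\begin{equation}\label{normal}
\bn{U(t)}s\les1+\int_0^tM+\bn{\pb U}{s-1}+\bn U{s-1}+\bn\Phi s,
\end{equation}
where the last three norms are taken on $Q_t$.

\section{Closing the estimates}\label{S5}

\subsection{Proof of Proposition \ref{P}}\label{S51}
By \eqref{aniso}, Lemma \ref{Lcalc}(iv), and Lemma \ref{Lsurf}, the last three terms of \eqref{normal} are at most $\ep M(t)+C_\ep E(t)$. Also $\bn{U(t)}s\les1$ for $t\le0$. Using \eqref{slices} and choosing $\ep$ small, we get $M(t)\les E(t)+\int_0^tM$. With \eqref{tan}, this gives
\[
M(t)^2\les M(t)+\int_0^tM^2 .
\]
Young's and Gronwall's inequalities yield $M(T)\les1$.

It remains to bound $\sE(t)$. By Lemma \ref{Lsurf}, the part of the extension of $\psi$ with space-time frequency $\la$ and spatial frequency $\mu$ has norm $O(\la^{1/2-s}c_\la\min(\la^{-1},\mu^{-2}))$ in $X$. It vanishes unless $\la\gtrsim\mu$. Therefore
\[
\norm{\Delta_\mu(\pa_t^j\psi(t))}_{L^2}\les\sum_{\la\gtrsim\mu}\la^{j+1/2-s}c_\la\min(\la^{-1},\mu^{-2}).
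\]
For $j<k$ we have $j+\frac12-s\le-\theta$, and the sum is $O(\mu^{j-s-3/2}c_\mu)$. For $j=k$ it is at most
\[
\mu^{-2}\sum_{\la\le\mu^2}\la^{1-\theta}c_\la+\sum_{\la>\mu^2}\la^{-\theta}c_\la\les\mu^{-2\theta}c_{\mu^2}.
\]
Now \eqref{comp} applies at time $t$, so $\sE(t)\les1$. Finally, $U$ is bounded in $C^{1+\nu}(Q_T)$ by Lemma \ref{Lcalc}(iii), and $\Phi$ is bounded in $W^{2,\infty}$. Hence $\sK(t)\le\sK(0)+Ct^\nu$.\qed

\subsection{Proof of Theorem \ref{T1}}\label{S52}
By Lemma \ref{Lell}(ii), $\norm{d(0)}_{\HH^s}\le C(\sN_s(0))$. Extend $U^\flat(0)$ to $\TT^3$. Let $b_\la$ be the sum of the norms, in the respective factors of $\HH^s$, of the dyadic blocks of frequency $\la$ of the entries of $d(0)$. For the last entry, we count the block of frequency $\mu$ at $\la=\mu^2$ instead. Then $\norm b_{\ell^2}\le A$, with $A$ depending only on $\sN_s(0)$. The sequence
\begin{equation}\label{env}
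c_\la=\max\Big(\la^{-\nu},\ A^{-1}\sup_\mu b_\mu\min(\la/\mu,\mu/\la)^\nu\Big)
\end{equation}
is an envelope with $\norm c_{\ell^2}\le C$, and $\sE(0)\le CA$. Since $\norm{d(t)}_{\HH^s}\les\norm c_{\ell^2}\sE(t)$, Proposition \ref{P} gives (i).

For (ii), let $s'=s-\theta/2$. This exponent has the same $k$, with $\theta'=\theta/2$. Hence $\sN_{s'}(0)\le C(\sM_s(0))$ by Lemma \ref{Lell}(ii). We apply Proposition \ref{P} with $s'$, the envelope \eqref{env}, and a constant $K\ge\sK(0)+2$ depending only on $\sM_s(0)$. As long as $t\le1$ and $\sK\le K$ on $[0,t]$, we get $\sK(t)\le\sK(0)+C(K)t^{\nu'}$, where $\nu'>0$ corresponds to $s'$. Choose $T_*\le1$ with $C(K)T_*^{\nu'}\le1$. Then (ii) follows by continuity.\qed

\subsection{Proof of Corollary \ref{C1}}
Here $k=3$ and $2\theta=1$. By Theorems \ref{T1} and \ref{T3}(i), it suffices to show that, when $\sM_3$ is bounded, each of $\norm{\pa_t^3\psi}_{H^1}$ and $\norm{\Delta\dive u}_{H^{-1}(\Ga(t))}$ controls the other. From \eqref{Ea}--\eqref{Eb},
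\[
(\pa_t+u\cdot\nabla)^3p=-\varrho\,p'(\varrho)^2\Delta\dive u+\cdots,
\]
where the omitted terms contain derivatives of order at most two and are at most linear in those of order two. Their traces are bounded in $L^2$. The trace of the left side is $D^3P$, where $P$ is the trace of $p$. In each term of $D^3P-\pa_t^3P$ at least one derivative on $P$ is spatial, so Lemma \ref{Lell}(ii) bounds this difference in $H^{-1/2}$. The same lemma and \eqref{Ed} give $\pa_t^3P=-\sigma\nb\cdot(a\nb\pa_t^3\psi)+O_{L^2}(1)$. Thus
\[
\sigma\nb\cdot(a\nb\pa_t^3\psi)=\varrho\,p'(\varrho)^2\Delta\dive u|_{\Ga(t)}+O_{H^{-1}}(1).
\]
Since $\pa_t^3\psi$ is bounded in $L^2$, the claim follows by ellipticity.\qed

\section{Local well-posedness}\label{S6}

\subsection{Smooth compatible data}
Given smooth functions $U^\flat(0)$ and $\psi(t,x')$, the system \eqref{sys} with $\Phi=x_3\psi$ determines all the derivatives $\pa_t^jU^\flat(0)$. We call smooth data \emph{fully compatible} if, for some $\psi$ with the given derivatives up to order $k$, the conditions \eqref{Ec}--\eqref{Ee} hold to infinite order at $t=0$.

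\begin{lemma}\label{Ldata}
Let $d\in\cD^s$, and let $d^\ell\in\HH^s$ be smooth. Suppose that $d^\ell\to d$, where the last entry is only required to converge in $H^\theta$. Then, for large $\ell$, one can make $d^\ell$ fully compatible by adding to its first entry a smooth function that tends to zero in $H^s$.
\end{lemma}

\begin{proof}
Take $\psi=\sum_{j\le k}t^j\psi_j^\ell/j!$, where $\psi^\ell_j$ are the entries of $d^\ell$. We remove the defects $\pa_t^jg_i(0)$ for $j=0,1,2,\dots$ in turn. We describe this on $\Ga_1$; the bottom is treated in the same way, with $N=e_3$.

Add to $U^\flat(0)$ a function $Z$ with $\pa_3^iZ=0$ on $\Ga_1$ for $i<j$, and $\pa_3^jZ=z$ there. This does not change $\pa_t^iU^\flat(0)|_{\Ga_1}$ for $i<j$. It changes $\pa_t^jU^\flat(0)|_{\Ga_1}$ by $(-B)^jz$, where $B=(\cA^0)^{-1}\cA^3$. After the step $j=0$ we have $w=0$ on $\Ga_1$, and so
\[
B(q,v)=J^{-1}(v\cdot N/\gamma,\ qN/\varrho).
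\]
This map is invertible on the plane $\RR\times\RR N$. Hence a unique $z$ in that plane cancels $\pa_t^jg_1(0)$ and $\pa_t^jg_2(0)$. It is linear in these defects, with coefficients that are smooth functions of $(p,\psi,\nb\psi)$ at $t=0$.

For $j<k$, \eqref{prod} shows that the defects depend continuously on the data, with values in $H^{s-1/2-j}$. They vanish for $d$, so $z\to0$ in that space as $\ell\to\infty$. Then
\[
Z=\frac{(x_3-1)^j}{j!}\sum_\mu\chi(4\mu(x_3-1))\Delta_\mu z
\]
tends to zero in $H^s$. For $j\ge k$ we take $Z=(x_3-1)^j\chi((x_3-1)/\ep)z/j!$. Since $s<j+\frac12$, we can choose $\ep$ so that the norms of $Z$ in $H^s$ and $H^j$ are at most $2^{-j-\ell}$. The sum of all corrections then converges in $C^\infty$ and has the required properties.
\end{proof}

\subsection{Smooth solutions}

\begin{proposition}\label{Psmooth}
Fully compatible data generate a smooth solution on some interval $[0,\ep]$.
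\end{proposition}

\begin{proof}
We use the Nash--Moser theorem \cite[Theorems II.3.1.1 and III.1.1.1]{Ham} in the following form. Let $\cP$ be a smooth tame map between tame Fr\'echet spaces, defined on an open set. If its derivative is invertible at each point of that set, and the inverses form a continuous tame family, then $\cP$ is locally invertible.

\smallskip\noindent\emph{Step 1. The nonlinear map.}
Let $\eta_0(x)=(x',x_3\psi(0,x'))$ and $R_0=(\varrho(0)\circ\eta_0)\det\nabla\eta_0$. Consider smooth maps $\eta(t,x)$ that are $C^1$ close to $\eta_0$ and satisfy $\eta_3=0$ on $\Ga_0$. The horizontal part $\eta'$ of $\eta|_{\Ga_1}$ is then a diffeomorphism of $\TT^2$. Set
\[
R=R_0/\det\nabla\eta,\qquad\varrho=R\circ\eta^{-1},\qquad\psi=\eta_3|_{\Ga_1}\circ(\eta')^{-1}.
\]
With the enthalpy $\mathsf h$ given by $\mathsf h'(\varrho)=p'(\varrho)/\varrho$, define
\[
\cP(\eta)=\Big(\pa_t^2\eta+(\nabla\eta)^{-T}\nabla\mathsf h(R),\ \ p(R)|_{\Ga_1}\circ(\eta')^{-1}-\sigma\cH(\psi)\Big).
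\]
A zero of $\cP$ gives a solution of \eqref{E} with $u=\pa_t\eta\circ\eta^{-1}$. By Borel's lemma, applied to the formal flow of the formal solution, there is such a map $\eta^a$ on a short interval $[0,T_0]$ that has the given data and for which $\cP(\eta^a)$ is flat, that is, vanishes to infinite order at $t=0$.

Let $\xi$ range over the flat smooth fields on $[0,T_0]\times\overline\Om$ with $\xi_3=0$ on $\Ga_0$, and take the flat smooth pairs as the target space. Both spaces are tame, being tame direct summands of spaces of smooth functions on tori, by Seeley's extension. The map $\xi\mapsto\cP(\eta^a+\xi)$ is smooth and tame near zero, since it is built from differential operators, restriction, composition, and inversion of diffeomorphisms \cite[Section II.2]{Ham}.

Suppose that the theorem applies. Then the range of $\cP$ contains a neighborhood of $\cP(\eta^a)$. For small $\ep$, this neighborhood contains the translate $\cP(\eta^a)(t-\ep)$, extended by zero to $t<\ep$. Its preimage is the required solution on $[0,\ep]$. It remains to invert the derivative of $\cP$ near $\eta^a$.

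\smallskip\noindent\emph{Step 2. The linearization.}
Write the variation of $\eta$ as $\xi=R_0^{-1}(\nabla\eta)Y$. Then $\xi_3=0$ on $\Ga_0$ if and only if $Y_3=0$ there. By the Piola identity, the variation of $\varrho$ at a fixed Eulerian point is $-\dive_y(\varrho\xi)=-\dive Y/\det\nabla\eta$. That of $\mathsf h$ is thus
\[
\dot{\mathsf h}=-\beta\dive Y,\qquad\beta=\mathsf h'(R)/\det\nabla\eta>0.
\]
The variation of $\psi$ is $\phi=(\xi\cdot N)\circ(\eta')^{-1}$, and $Y_3=R\det(\nb\eta')\,\phi\circ\eta'$ on $\Ga_1$. The two components of $D\cP(\eta)\xi$, written in Eulerian variables, are
\[
\pa_t^2\xi+\nabla_y\dot{\mathsf h}+(\nabla_y^2\mathsf h)\xi,\qquad\varrho\dot{\mathsf h}+(\pa_{y_3}p)\phi+\sigma\nb\cdot(a\nb\phi),
\]
where $\pa_t$ is taken at fixed $x$. We multiply the first by $(\nabla\eta)^T$ and the second by $-1/\varrho$. The linearized problem becomes
\begin{equation}\label{LP}
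\begin{gathered}
G\pa_t^2Y+B_1\pa_tY+B_0Y-\nabla(\beta\dive Y)=f\ \text{ in }\Om,\\
\beta\dive Y+\mathsf LY_3=g\ \text{ on }\Ga_1,\qquad Y_3=0\ \text{ on }\Ga_0,
\end{gathered}
\end{equation}
with $f,g$ smooth and flat. Here $G=R_0^{-1}(\nabla\eta)^T\nabla\eta$ is positive, $B_0,B_1$ are matrices, and
\[
\int_{\Ga_1}(\mathsf LY_3)\tilde Y_3\,dx'=\int_{\TT^2}\big(\sigma a\nb\phi\cdot\nb\tilde\phi-(\pa_{y_3}p)\phi\tilde\phi\big)\,dy'.
\]
Thus $\mathsf L$ is a symmetric elliptic operator of second order. All coefficients are smooth functions of $x$ and finitely many derivatives of $\eta$.

\smallskip\noindent\emph{Step 3. Regularity in time.}
Let $\mathfrak c$ denote the coefficients of \eqref{LP}. We restrict $\eta$ to a neighborhood of $\eta^a$ in which they are bounded in $C^4$, with uniform positivity and ellipticity. Normalize $\norm{(f,g)}_{C^4}=1$, fix $l\ge1$, and define $\Lambda$ by $\Lambda^l=1+\norm{(\mathfrak c,f,g)}_{C^{l+4}}$. By interpolation,
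\begin{equation}\label{Lam}
\norm{(\mathfrak c,f,g)}_{C^{i+4}}\les\Lambda^i,\qquad0\le i\le l.
\end{equation}
Consider the Hilbert space
\[
\cV=\{Y\in L^2(\Om)^3:\ \dive Y\in L^2,\ Y_3|_{\Ga_1}\in H^1,\ Y_3|_{\Ga_0}=0\}.
\]
The symmetric form $\mathfrak a(Y,Z)=\int_\Om\beta\dive Y\dive Z+\int_{\Ga_1}(\mathsf LY_3)Z_3$ is bounded on $\cV$. It is coercive modulo $L^2$, by G\aa rding's inequality and the normal trace estimate $\norm{Y_3}_{H^{-1/2}(\Ga_1)}\le\ep\norm{\dive Y}_{L^2}+C_\ep\norm Y_{L^2}$. The weak form of \eqref{LP} is
\[
(G\pa_t^2Y+B_1\pa_tY+B_0Y,Z)+\mathfrak a(Y,Z)=(f,Z)+\int_{\Ga_1}gZ_3,\qquad Z\in\cV .
\]
Its Galerkin approximations with zero data are smooth and flat in $t$. Differentiate $j$ times and test with $\pa_t^{j+1}Y$. Integrate by parts in time in the term with $g$ and in the terms $(\pa_t^i\mathfrak a)(\pa_t^{j-i}Y,\pa_t^{j+1}Y)$ with $i\ge1$. Induction on $j$, \eqref{Lam}, and Gronwall's inequality give
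\begin{equation}\label{timereg}
\norm{\pa_t^{j+1}Y}_{L^2}+\norm{\pa_t^jY}_\cV\les\Lambda^j,\qquad j\le l,
\end{equation}
uniformly in time. In the limit we obtain a unique flat solution $Y\in C^\infty([0,T_0];\cV)$ of \eqref{LP}, and it satisfies \eqref{timereg}.

\smallskip\noindent\emph{Step 4. Regularity in space.}
We show by induction on $i$ that $Y\in C^\infty([0,T_0];H^i)$ and
\begin{equation}\label{spacereg}
\norm{\pa_t^jY}_{H^i}\les\Lambda^{i+j},\qquad i+j\le l .
\end{equation}
The case $i=0$ is contained in \eqref{timereg}. For $i\ge1$ we first note that
\begin{equation}\label{divb}
\norm{\pa_t^j\dive Y}_{H^{i-1}}+\norm{\pa_t^jY_3}_{H^{i-1/2}(\Ga_1)}\les\Lambda^{i+j}.
\end{equation}
For $i=1$ this follows from \eqref{timereg}. For $i\ge2$, the interior equation and \eqref{spacereg} with $i-2$ bound the divergence, and the elliptic equation on $\Ga_1$ then bounds $Y_3$.

Integrating the interior equation twice in time, we see that $GY+\mathcal RY-\pa_t^{-2}f$ is a gradient. Here $\pa_t^{-1}=\int_0^t$, and $\mathcal RY=\pa_t^{-1}(B_1'Y)+\pa_t^{-2}(B_0'Y)$ for smooth matrices $B_0',B_1'$. Let $Y^0$ be the field with the same divergence and normal trace as $Y$ for which $GY^0-\pa_t^{-2}f$ is a gradient. Let $\Pi F$ be the divergence-free field, tangent to $\pa\Om$, for which $G\Pi F-F$ is a gradient. Both are found by solving a Neumann problem for $\dive(G^{-1}\nabla\,\cdot\,)$, and
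\[
Y=Y^0-\Pi\mathcal RY .
\]
By elliptic regularity, \eqref{Lam}, and \eqref{divb}, the field $Y^0$ obeys \eqref{spacereg}. Also $\norm{(\pa_t^j\Pi)F}_{H^i}\les\sum_{i'\le i}\Lambda^{j+i-i'}\norm F_{H^{i'}}$. This Volterra equation is uniquely solvable by iteration, both in $C([0,T_0];L^2)$ and in $C([0,T_0];H^i)$. Hence $Y$ belongs to the latter space. Gronwall's inequality gives \eqref{spacereg} for $j=0$. Differentiation gives it for $j\ge1$, since $\pa_t^j\mathcal RY$ contains at most $j-1$ time derivatives of $Y$.

Thus $Y$ is smooth. Undoing the normalization, we have the tame estimate
\[
\norm Y_{H^l([0,T_0]\times\Om)}\le C_l\big(\norm{(f,g)}_{C^{l+4}}+\norm{\mathfrak c}_{C^{l+4}}\norm{(f,g)}_{C^4}\big).
\]
Applied to the difference of two solutions, it also shows that the inverse depends continuously on $\eta$. The Nash--Moser theorem therefore applies.
\end{proof}

\subsection{Uniqueness}
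Consider two solutions in $C([0,T];\cD^s)$ with the same data, indexed by $1$ and $2$, and work in Eulerian variables. Extend $u_2$ and $\log\varrho_2$ above their free surface by Seeley's operator in the flattened variables. Then $U_2=(p_2,u_2)$ is bounded in $H^s$, and $\pa_tU_2$ in $H^{s-1}$, on a slab containing both fluids. Put $V=(q,v)=U_1-U_2$ in $\Om_1(t)$, $\phi=\psi_1-\psi_2$, and
\[
\mathsf e(t)=\norm V_{L^2(\Om_1(t))}^2+\norm\phi_{H^1}^2 .
\]
The extension solves the Euler equations with an error $F\in L^\infty H^{s-1}\subset L^\infty W^{1,3}$ that vanishes for $y_3<\psi_2$. Poincar\'e's inequality on vertical segments gives
\[
\norm F_{L^2(\Om_1)}\les\norm{\phi\,\pa_3F}_{L^2}\les\norm\phi_{L^6}\les\mathsf e^{1/2}.
\]
The energy estimate on $\Om_1(t)$ therefore reads
\[
\frac12\frac d{dt}\int_{\Om_1}A^0(p_1)V\cdot V+\int_{\TT^2}(q\,v\cdot N_1)|_{y_3=\psi_1}=O(\mathsf e).
\]
On $y_3=\psi_1$ the boundary conditions give
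\[
q=-\sigma\nb\cdot(\bar a\nb\phi)+b_1\phi,\qquad v\cdot N_1=\pa_t\phi+u_2'|_{y_3=\psi_2}\cdot\nb\phi+b_2\phi .
\]
Here $\bar a$, $-b_1$, and $-b_2$ are the averages of $a$, $\pa_3p_2$, and $\pa_3u_2\cdot N_1$ over the graphs of $\psi_2+r\phi$, $0\le r\le1$. The matrix $\bar a$ is symmetric, positive, and Lipschitz. The functions $b_i$ are bounded in $H^{s-3/2}(\TT^2)$, so they are multipliers on $H^1$. Moreover $\pa_tb_1$ is bounded in $L^2$, because $s-2>1/2$. Using $H^1\subset L^4$, we find that the boundary integral equals
\[
\frac12\frac d{dt}\int_{\TT^2}(\sigma\bar a\nb\phi\cdot\nb\phi+b_1\phi^2)+O(\mathsf e).
\]
Hence $\mathsf e(t)\les\norm{\phi(t)}_{L^2}^2+\int_0^t\mathsf e$. Absorbing the high Fourier modes of $\phi$, we obtain, for some $\Lambda$,
\[
\mathsf e(t)\les\sum_{|\xi|\le\Lambda}|\hat\phi(t,\xi)|^2+\int_0^t\mathsf e .
\]
Now test $\gamma(p_1)(\pa_t+u_1\cdot\nabla)q+\dive v=O_{L^2}(\mathsf e^{1/2})$ with $e^{-i\xi\cdot y'}\chi((\psi_1-y_3)/\ep)$, and integrate by parts in space and time. The formula for $v\cdot N_1$ gives
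\[
|\hat\phi(t,\xi)|\le C\ep^{1/2}\norm{q(t)}_{L^2}+C_{\ep,\xi}\int_0^t\mathsf e^{1/2}.
\]
For small $\ep$ we conclude that $\mathsf e(t)\les\int_0^t\mathsf e$. Thus $\mathsf e=0$.

\subsection{Proof of Theorem \ref{T2}}
A smooth solution can be continued as long as $\sK$ is bounded. Indeed, Theorem \ref{T1}(i) then bounds all its Sobolev norms, so it extends smoothly to the endpoint. The data there are fully compatible, and Proposition \ref{Psmooth} applies. In particular, smooth solutions exist up to the time given by Theorem \ref{T1}(ii).

Let $d_0\in\cD^s$ satisfy $\sM_s\le A$. By Lemma \ref{Ldata}, there are fully compatible $d_0^\ell\to d_0$ in $\HH^s$; consider any such sequence. The case $j=0$ of Lemma \ref{Lell}(ii) uses only \eqref{Ed}, so it applies to $d_0$. It follows that $\sM_s\le C(A)$ for $d_0^\ell$ when $\ell$ is large. The smooth solutions $d^\ell$ thus exist on an interval $[0,T_*]$ depending only on $A$, with $\sK$ uniformly bounded.

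Every subsequence has a further subsequence with $\sum\norm{d_0^\ell-d_0}_{\HH^s}<\infty$. Along it, the sequences $b_\la$ of Section \ref{S52} have a common majorant in $\ell^2$, so \eqref{env} provides a common envelope $c\in\ell^2$. By Proposition \ref{P}, the states $d^\ell(t)$ lie in a fixed compact subset of $\HH^s$. They are equicontinuous in time with values in $L^2$, because $U^\flat$ is Lipschitz, $\bn\psi{s+1/2}$ is bounded, and $s+\frac12-\nu>k$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T_*];\HH^s)$. The limit is a classical solution with values in $\cD^s$ and with data $d_0$. By uniqueness, the whole sequence converges to it. This proves existence.

If data in $\cD^s$ converge to $d_0$, we approximate each of the corresponding solutions by a smooth one and apply what we just proved. This gives continuous dependence.

Finally, suppose that $\sK\le K$ on a bounded interval of existence $[0,T)$, and let $T'<T$. Applying the above finitely many times, we approximate the solution in $C([0,T'];\HH^s)$ by smooth solutions with $\sK\le K+1$. Theorem \ref{T1}(i) then bounds $\norm{d(t)}_{\HH^s}$, and hence $\sM_s(t)$, independently of $T'$. The solution therefore extends beyond $T$.\qed

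\section{Sharpness}\label{S7}

We prove the three parts of Theorem \ref{T3} in order.

\subsection{Necessity of the boundary norm}
Let $Q=(0,T)\times\Om$ and $\Sigma=(0,T)\times\TT^2$. Constants may depend on $T$, $1/T$, and $\sup\sM_s$. The proof of the bounds for $\psi$ in Lemma \ref{Lsurf} uses only Lemma \ref{Lell}(i), Lemma \ref{Lcalc}(ii)--(v), and \eqref{D1}. The last two hold also for the usual space-time Sobolev norms: one takes $X=L^2_{t,x}$ and $c=1$, and replaces the supremum in $\tau$ by the norm of $L^2(d\tau/\tau)$. On $\Sigma$ we have $g_i=0$, so the same proof gives
\begin{equation}\label{sob}
\norm\psi_{H^{s+1/2}(\Sigma)}+\norm{\nb^2\psi}_{H^{s-1/2}(\Sigma)}\les1+\norm{U^\flat}_{H^s(Q)}.
\end{equation}
We express $\pa_tU^\flat$ by \eqref{sys}, and then use interpolation and \eqref{sob}:
\begin{align*}
\norm{U^\flat}_{H^s(Q)}&\les1+\norm{(U^\flat,\nabla U^\flat)}_{H^{s-1}(Q)}+\norm\psi_{H^s(\Sigma)}\\
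&\le\ep\norm{U^\flat}_{H^s(Q)}+C_\ep\big(1+\norm{U^\flat}_{L^2(0,T;H^s)}\big).
\end{align*}
By Lemma \ref{Lell}(ii), both sides of \eqref{sob} are therefore bounded. If $\xi_0$ denotes the time frequency, then
\[
|\xi_0|^k\langle\xi\rangle^{2\theta}=|\xi_0|^{s-1/2}|\xi_0|^{1-\theta}\langle\xi\rangle^{2\theta}\le|\xi_0|^{s-1/2}\big(|\xi_0|+\langle\xi\rangle^2\big).
\]
After extending $\psi$ in time, we conclude that $\pa_t^k\psi$ is bounded in $L^2(0,T;H^{2\theta})$. Hence $\sN_s(t_0)\les1$ for some $t_0\in(0,T)$. The equations are invariant under $(t,u)\mapsto(t_0-t,-u)$, so Theorem \ref{T1}(i) gives $\sN_s(0)\les1$. This proves (i).

For (ii), start from the rest state and replace its last entry by $\ell^{-2\theta}(\log\ell)\cos(\ell x_1)$. This tends to zero in $H^r$ for all $r<2\theta$, in particular in $H^\theta$, and its $H^{2\theta}$ norm tends to infinity. Lemma \ref{Ldata} makes these data fully compatible with $U^\flat(0)\to0$ in $H^s$. By Section \ref{S6}, the smooth solutions exist on a common interval $[0,T_*]$, with $\sK$ bounded. By (i), $\sup_{[0,T]}\sM_s\to\infty$ for each $T\le T_*$. Since $\sK$ is bounded, (ii) follows.

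\subsection{Half-integer exponents}
Let $\mathsf r=\int_{\bar\varrho}^\varrho\sqrt{p'(b)}\,db/b$, and let $\mathsf c(\mathsf r)=\sqrt{p'(\varrho)}$ and $\mathsf c_0=\mathsf c(0)$. Equations \eqref{Ea}--\eqref{Eb} become
\begin{equation}\label{sym}
(\pa_t+u\cdot\nabla)\mathsf r+\mathsf c(\mathsf r)\dive u=0,\qquad(\pa_t+u\cdot\nabla)u+\mathsf c(\mathsf r)\nabla\mathsf r=0 .
\end{equation}
They have the simple waves $\mathsf r=v(t,y_3)$, $u=ve_3$, where $\pa_tv+(v+\mathsf c(v))\pa_3v=0$.

Let $s\ge5/2$ be a half-integer, and fix $T=\min(\ep,1,1/(4\mathsf c_0))$. Extension by zero is unbounded from $H_0^s(0,1)$ to $H^s(\RR)$ \cite[Chapter 1, Theorem 11.4]{LM}. Thus there are $v_0\in C_c^\infty(0,\frac12)$ with $\norm{v_0}_{H^s(0,1)}$ arbitrarily small and $\norm{v_0}_{H^s(\RR)}$ arbitrarily large. Since $v_0$ is small in $C^1$, the wave is smooth on $[0,T]$, with $|v|+|\pa_3v|\le1$. Its support moves with speed $\mathsf c_0$, so together with $\psi=1$ it solves \eqref{E}. At time $T$ it is supported in $[\mathsf c_0T,3/4]$. The standard $H^s$ estimate on the line, applied backward in time, gives
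\[
\norm{v_0}_{H^s(\RR)}\le C\norm{v(T)}_{H^s(\RR)}\le C_T\norm{v(T)}_{H^s(0,1)}.
\]
This proves (iii) for half-integers.

\subsection{Exponents below $5/2$}
Let $3/2<s<5/2$. X.~Luo \cite[Theorem 1.1]{XL} proved that for every $\ep'>0$ there is a divergence-free $W_0\in C_c^\infty(\RR^3)$ with $\norm{W_0}_{H^s}\le\ep'$ whose smooth incompressible Euler solution $W$ exists up to a time $t^*$ at which $\norm{W(t^*)}_{\dot H^s}\ge1/\ep'$. Let $\pi$ be its pressure. We transfer this solution to \eqref{E} by scaling; see \cite{FWW} for a similar transfer to another system.

Solve \eqref{sym} on $\RR^3$ with data $(0,\mathsf mW_0)$, where $\mathsf m$ is small, and argue as Klainerman and Majda \cite{KM}. The functions $\mathsf m^{-1}(\mathsf r,u)(t/\mathsf m,y)$ solve a symmetric hyperbolic system whose only unbounded part is $\mathsf c_0/\mathsf m$ times a skew-adjoint operator with constant coefficients. This part drops out of all energy estimates. The pair $(\mathsf m\pi/\mathsf c_0,W)$ satisfies the system and the initial condition up to errors $O(\mathsf m)$ in every Sobolev space. Hence, for small $\mathsf m$, the solution is smooth up to time $t^*/\mathsf m$, and $\mathsf m^{-1}u(t^*/\mathsf m)\to W(t^*)$ in $H^s$ as $\mathsf m\to0$.

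Now fix $y_0\in\Om$ and consider the solution $(\mathsf r,u)(\Lambda t,\Lambda(y-y_0))$, where $\mathsf m\Lambda^{s-3/2}=1$ and $\Lambda\to\infty$. It is defined up to the time $T=t^*\Lambda^{s-5/2}$, which tends to zero. By finite speed of propagation, it is supported within a distance $O(\Lambda^{-1})+\mathsf c_0T$ of $y_0$. For large $\Lambda$ it therefore gives a solution of \eqref{E} with $\psi=1$. Its initial $H^s$ norm is $O(\ep')$, while the $\dot H^s$ norm of its velocity at time $T$ tends to $\norm{W(t^*)}_{\dot H^s}\ge1/\ep'$. Taking $\ep'$ small completes the proof of Theorem \ref{T3}.\qed

\begin{thebibliography}{99}

\bibitem{Au} C.~Audiard, \emph{On the sharp regularity of solutions to hyperbolic boundary value problems}, arXiv:2206.13293.

\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin and R.~Danchin, Fourier Analysis and Nonlinear Partial Differential Equations, Springer, 2011.

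\bibitem{CHS} D.~Coutand, J.~Hole and S.~Shkoller, \emph{Well-posedness of the free-boundary compressible 3-D Euler equations with surface tension and the zero surface tension limit}, SIAM J. Math. Anal., \textbf{45} (2013), 3690--3767.

\bibitem{DVL} R.~A.~DeVore and G.~G.~Lorentz, Constructive Approximation, Springer, 1993.

\bibitem{DK} M.~M.~Disconzi and I.~Kukavica, \emph{A priori estimates for the 3D compressible free-boundary Euler equations with surface tension in the case of a liquid}, Evol. Equ. Control Theory, \textbf{8} (2019), 503--542, arXiv:1708.00861.

\bibitem{DL} M.~M.~Disconzi and C.~Luo, \emph{On the incompressible limit for the compressible free-boundary Euler equations with surface tension in the case of a liquid}, Arch. Ration. Mech. Anal., \textbf{237} (2020), 829--897.

\bibitem{FWW} Z.~Feng, Y.~Wang and J.~Wu, \emph{Sharp Sobolev thresholds and rapid rotation for Navier--Stokes equations with fractional horizontal dissipation}, arXiv:2611.24356.

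\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, 2001.

\bibitem{Ham} R.~S.~Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc., \textbf{7} (1982), 65--222.

\bibitem{HLW} J.~Huang, S.~Li and C.~Wang, \emph{Local well-posedness for compressible capillary-gravity water waves with acute contact angles}, arXiv:2608.16007.

\bibitem{IPTT} M.~Ifrim, B.~Pineau, D.~Tataru and M.~A.~Taylor, \emph{Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations}, arXiv:2309.05625.

\bibitem{Kato} T.~Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Ration. Mech. Anal., \textbf{58} (1975), 181--205.

\bibitem{KM} S.~Klainerman and A.~Majda, \emph{Compressible and incompressible fluids}, Comm. Pure Appl. Math., \textbf{35} (1982), 629--651.

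\bibitem{La} D.~Lannes, \emph{Well-posedness of the water-waves equations}, J. Amer. Math. Soc., \textbf{18} (2005), 605--654.

\bibitem{Li} L.~Li, \emph{A regularity result for the free boundary compressible Euler equations of a liquid}, arXiv:2212.06918.

\bibitem{Lin} H.~Lindblad, \emph{Well posedness for the motion of a compressible liquid with free surface boundary}, Comm. Math. Phys., \textbf{260} (2005), 319--392.

\bibitem{LM} J.-L.~Lions and E.~Magenes, Non-Homogeneous Boundary Value Problems and Applications, Vol.~I, Springer, 1972.

\bibitem{LZ} C.~Luo and J.~Zhang, \emph{Compressible gravity-capillary water waves with vorticity: local well-posedness, incompressible and zero-surface-tension limits}, arXiv:2211.03600.

\bibitem{LRZ} T.~Luo and R.~Zhang, \emph{Hadamard local well-posedness for compressible liquids with a free surface}, arXiv:2609.40163.

\bibitem{XL} X.~Luo, \emph{Illposedness of incompressible fluids in supercritical Sobolev spaces}, arXiv:2404.07813.

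\bibitem{RM} J.~B.~Rauch and F.~J.~Massey, \emph{Differentiability of solutions to hyperbolic initial-boundary value problems}, Trans. Amer. Math. Soc., \textbf{189} (1974), 303--318.

\bibitem{Sch} S.~Schochet, \emph{The compressible Euler equations in a bounded domain: existence of solutions and the incompressible limit}, Comm. Math. Phys., \textbf{104} (1986), 49--75.

\bibitem{See} R.~T.~Seeley, \emph{Extension of $C^\infty$ functions defined in a half space}, Proc. Amer. Math. Soc., \textbf{15} (1964), 625--626.

\bibitem{Tao} T.~Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys., \textbf{224} (2001), 443--544.

\bibitem{TW} Y.~Trakhinin and T.~Wang, \emph{Well-posedness for the free-boundary ideal compressible magnetohydrodynamic equations with surface tension}, arXiv:2104.03659.

\bibitem{WZZZ} C.~Wang, Z.~Zhang, W.~Zhao and Y.~Zheng, \emph{Local well-posedness and break-down criterion of the incompressible Euler equations with free boundary}, Mem. Amer. Math. Soc., \textbf{270} (2021).

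\bibitem{QW} Q.~Wang, \emph{Rough solutions of the 3-D compressible Euler equations}, arXiv:1911.05038.

\end{thebibliography}
\end{document}
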